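\documentclass[12pt,reqno]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem*{conjecture}{Conjecture}
\newtheorem*{question}{Question}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\newcommand{\mA}{\mathbb A}
\newcommand{\mP}{\mathbb P}
\newcommand{\mQ}{\mathbb Q}
\newcommand{\mZ}{\mathbb Z}
\newcommand{\cO}{\mathcal O}
\newcommand{\bI}{\mathbf I}
\newcommand{\KM}{\mathbf K^{M}}
\newcommand{\KMW}{\mathbf K^{MW}}
\newcommand{\fa}{\mathfrak a}
\DeclareMathOperator{\Spec}{Spec}

\begin{document}

\title[Murthy's splitting conjecture]{Murthy's splitting conjecture for affine algebras in arbitrary characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{Projective modules, unimodular elements, Chern classes, obstruction theory, henselization, Chow cohomology}
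\subjclass[2020]{Primary 13C10; Secondary 14F42, 14C15, 19A13.}

\begin{abstract}
The paper treats projective modules over a finitely generated algebra $A$ over an algebraically closed field. It is shown that a module of rank at least $\dim A-1$ has a free summand of rank one if and only if its top Chern class vanishes. For smooth algebras this proves Murthy's splitting conjecture in every characteristic. It was known in characteristic zero, and up to dimension four in odd characteristic. For singular algebras the Chern class is taken in Fulton's Chow cohomology, and the result is new in characteristic zero as well. The proof approximates the spectrum by smooth varieties and shows that the remaining obstruction groups vanish in the limit. An application to the number of generators of a projective module is given.
\end{abstract}

\maketitle

\section{Introduction}

The subject of this article is the splitting of projective modules over affine algebras. Throughout, $k$ is an algebraically closed field of arbitrary characteristic, an \emph{affine algebra} is a finitely generated commutative $k$-algebra, and projective modules are finitely generated and of constant rank. A projective $A$-module $P$ \emph{splits} if $P\cong Q\oplus A$ for some $Q$. When $P$ is the image of an idempotent matrix $e$, this says that $veu=1$ for some row $v$ and some column $u$ over $A$.

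Let $d=\dim A$. By Serre's theorem, every projective module of rank greater than $d$ splits. In rank $d$ the only obstruction is the top Chern class. This was proved by Murthy \cite{Mur94}, and completed for singular algebras by Krishna \cite{Kri}. Murthy \cite[p.~173]{Mur99} asked about the next rank, and the expected answer became known as his splitting conjecture \cite[Conjecture~1]{AF15}.

\begin{conjecture}
Let $A$ be a smooth affine algebra of dimension $d\ge2$. A projective $A$-module $P$ of rank $d-1$ splits if and only if $c_{d-1}(P)=0$ in $CH^{d-1}(\Spec A)$.
\end{conjecture}

Asok and Fasel \cite{AF14a,AF15} proved this for $d=3,4$ when $\operatorname{char}k\ne2$. Das \cite{Das} obtained a weaker form over $\overline{\mathbb F}_p$, $p\ne 2$. Asok, Bachmann and Hopkins \cite{ABH} proved the conjecture in characteristic zero, as an application of their $\mP^1$-suspension theorem. In characteristic $p$ that theorem is established in \cite{ABH} only after inverting $p$. We prove the conjecture in every characteristic (Theorem~\ref{smooth}) and then remove the smoothness assumption (Theorem~\ref{main}).

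Our plan is taken from the work of Brudnyi and Sasane on function algebras \cite[Theorems~2.8 and~4.1]{BS}. They regard a projective module as a vector bundle on the spectrum, approximate the spectrum by polyhedra, and trivialise the bundle by obstruction theory, using the vanishing of \v Cech cohomology in high degrees. Here smooth varieties replace polyhedra, and Morel's obstruction theory \cite{Mor} replaces the classical one. The vanishing of cohomology is a hypothesis in \cite{BS}, whereas we have to prove it.

In \S2 we treat smooth algebras. We follow the reduction of \cite{AF15} to a secondary obstruction, but we do not compute the homotopy sheaf that carries it. It is enough to know that one contraction of this sheaf is torsion, and this follows from the rational splitting of $SL_n$ in \cite{AFH}. In \S3 we prove the corresponding vanishing theorem for the henselization of a smooth variety along an arbitrary closed subscheme. The main theorem is deduced in \S4, and \S5 contains applications and examples. Two moving lemmas needed in \S3 are proved in the Appendix.

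\section{Smooth affine algebras}

Sheaves and cohomology refer to the Nisnevich topology unless stated otherwise. An \emph{\'etale neighbourhood} of a closed subscheme $Z$ of an affine scheme $T$ is an affine \'etale $T$-scheme that is an isomorphism over $Z$. Passing to it does not change cohomology with supports in $Z$. Vector bundles on $Z$, and $Z$-points of smooth affine $T$-schemes, extend to suitable \'etale neighbourhoods \cite[Tags 07M5, 07M7]{Sta}.

Let $M$ be a strictly $\mA^1$-invariant sheaf on smooth $k$-schemes, and let $M_{-n}$ be its $n$-fold contraction. Put $S_n=\mA^n\setminus\{0\}$, and write $\pi_i$ for $\mA^1$-homotopy sheaves. We recall the following results of Morel \cite[Chapters~3, 5, 6 and Lemma~7.33]{Mor}.

\begin{itemize}
\item[(M1)] On a smooth $Y$, the sheaf $M$ has a flasque Gersten resolution with terms $\bigoplus_{\operatorname{codim}y=i}M_{-i}(k(y))$. It computes both Zariski and Nisnevich cohomology, with or without supports. Thus a class of degree $i$ is supported in codimension $i$, and it is Zariski locally trivial if $i\ge1$.
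\item[(M2)] Such sheaves form an abelian category on which contraction is exact, and $\operatorname{Hom}(\KMW_n,M)=M_{-n}(k)$ for $n\ge1$.
\item[(M3)] For $n\ge2$, the space $S_n$ is $(n-2)$-connected and $\pi_{n-1}(S_n)=\KMW_n$. The pointed homotopy classes of maps from $S_n$ to a connected motivic space $\mathcal X$ form the group $\pi_{n-1}(\mathcal X)_{-n}(k)$. Over a field $F\supset k$, self-maps of $S_n$ are classified by their degree in $GW(F)$. Multiplying a coordinate by $u$ has degree $\langle u\rangle$. Raising it to the power $m$ has degree $m\in GW(k)=\mZ$.
\end{itemize}

Let $\bI^q$ be the unramified sheaf of $q$-th powers of the fundamental ideal of the Witt ring. There are exact sequences
\begin{equation}\label{filt}
\begin{gathered}
0\to\bI^{r+1}\to\KMW_r\to\KM_r\to0,\\
0\to\bI^{q+1}\to\bI^q\to\KM_q/2\to0;
\end{gathered}
\end{equation}
see \cite{Mor,OVV}, and \cite{Kat,Deg} for characteristic $2$. A field of transcendence degree less than $q$ over $k$ is $C_{q-1}$, so its $q$-fold Pfister forms are isotropic. Hence $\bI^q$ and $\KM_q/2$ vanish on smooth varieties of dimension less than $q$.

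By a \emph{coefficient sheaf} we mean a strictly $\mA^1$-invariant sheaf $M$ with an action of $\mathbb G_m$ under which squares act trivially. A line bundle $L$ on $Y$ defines a twist $M(L)$, which is isomorphic to $M$ if $L$ is a square. Since $M(L)$ is Zariski locally isomorphic to $M$, it satisfies (M1), and its cohomology with supports is invariant under $Y\times\mA^1\to Y$.

The sheaves $\pi_i(S_r)$, $r\ge2$, are examples. Indeed, $S_r$ is simply connected for $r\ge3$ and $S_2\simeq SL_2$ is a group, so $GL_r$ acts on $\pi_i(S_r)$ without reference to base points. The action can be tested on function fields. Elementary matrices act trivially, so it factors through the determinant, and squares act trivially by (M3). On $\KMW_r$ a unit $u$ acts by $\langle u\rangle$. This preserves the sheaves $\bI^q$ and is trivial on the quotients in \eqref{filt}.

Let $E$ be a vector bundle of rank $r\ge2$ on a smooth affine $Y$. Consider the Moore--Postnikov tower of the fibre sequence $S_r\to BGL_{r-1}\to BGL_r$. An \emph{$i$-section} of $E$ is a lift of its classifying map to the stage whose fibre over $BGL_r$ is the $i$-truncation of $S_r$. There is a canonical $(r-2)$-section.

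\begin{proposition}\label{obs}
Put $L=\det E$.
\begin{enumerate}
\item An $(i-1)$-section has an obstruction in $H^{i+1}(Y,\pi_i(S_r)(L))$, natural in $Y$. It vanishes if and only if the section lifts to an $i$-section.
\item $E$ splits if and only if it has an $i$-section for some $i\ge\max(r,\dim Y)$.
\item If $c_r(E)=0$, then the first obstruction $e(E)\in H^r(Y,\KMW_r(L))$ comes from $H^r(Y,\bI^{r+1}(L))$.
\end{enumerate}
\end{proposition}

\begin{proof}
Parts (1) and (2) combine the affine representability theorem \cite[Theorem~1]{AHW} with obstruction theory; see \cite[Appendix~B]{Mor} and \cite[\S6]{AF15}.

For (3), let $Y_1$ be the scheme of pairs $(v,\lambda)\in E\times_YE^*$ with $\lambda(v)=1$. It is smooth and affine, and $E$ splits on it, so $e(E)$ vanishes on $Y_1$. Now $Y_1$ is an affine bundle over the complement of the zero section of $E$. The localization sequence gives $CH^r(Y_1)=CH^r(Y)/c_r(E)CH^0(Y)=CH^r(Y)$. Hence the image of $e(E)$ in $H^r(Y,\KM_r)=CH^r(Y)$ is zero, and \eqref{filt} applies.
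\end{proof}

The next result is all that we need to know about the second homotopy sheaf. Its first step is the rational splitting of \cite[\S5]{AFH}, whose proof we include.

\begin{proposition}\label{tors}
For $r\ge2$, the group $\pi_r(S_r)_{-(r+1)}(k)$ is torsion.
\end{proposition}

\begin{proof}
Let $n\ge3$ and $m=(n-1)!$, and let $\varphi:S_n\to S_n$ raise the first coordinate to the power $m$. By Suslin's theorem \cite{Sus1}, the row $(x_1^m,x_2,\dots,x_n)$ is the first row of a matrix of determinant one over the quadric $\sum x_jy_j=1$. This quadric is an affine bundle over $S_n$. So $\varphi$ factors up to homotopy through the first row map $SL_n\to S_n$.

A simply connected motivic space has a functorial rationalization, which tensors the homotopy sheaves with $\mQ$ \cite[\S4]{AFH}. Let $\iota:S_n\to(S_n)_{\mQ}$ be this map. By (M3), we have $[S_n,(S_n)_{\mQ}]=\mQ$, the class of $\iota$ is $1$, and composition with $\varphi_{\mQ}$ is multiplication by $m$. Hence $\iota\simeq\varphi_{\mQ}\circ\psi$ for some $\psi$. It follows that $\varphi$, and therefore $SL_n\to S_n$, is surjective on all rational homotopy sheaves.

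The fibre sequences $SL_{n-1}\to SL_n\to S_n$ thus give exact sequences
\[
0\to\pi_r(SL_{n-1})\otimes\mQ\to\pi_r(SL_n)\otimes\mQ\to\pi_r(S_n)\otimes\mQ\to0 .
\]
The function $\delta(M)=\dim_{\mQ}M_{-(r+1)}(k)\otimes\mQ$ is additive by (M2). As $SL_2\simeq S_2$, we obtain
\[
\delta(\pi_r(SL_{r+2}))=\sum_{n=2}^{r+2}\delta(\pi_r(S_n)).
\]
The sheaf $\pi_r(SL_{r+2})$ is the Quillen $K$-theory sheaf $\mathbf K_{r+1}$ \cite[\S3]{AF14b}, whose $(r+1)$-fold contraction is $\mZ$. So the left side is $1$. The term with $n=r+1$ is $\delta(\KMW_{r+1})=1$. All other terms therefore vanish, including the one with $n=r$.
\end{proof}

We prove the vanishing statements with supports, since this form is needed in \S3. Let $X$ be a reduced affine $k$-scheme of finite type, and let $\Sigma\subset X$ be a closed subset such that $U=X\setminus\Sigma$ is smooth. Write $H^i_\Phi(U,-)$ for the direct limit of the groups $H^i_W(U,-)$, where $W$ runs over the closed subsets of $X$ disjoint from $\Sigma$. The sets $V(g)$ with $g|_\Sigma=1$ are cofinal among these.

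\begin{proposition}\label{van}
Suppose that $\dim X\le d$, where $d\ge3$.
\begin{enumerate}
\item If $M$ is a coefficient sheaf and $M_{-d}(k)$ is torsion, then $H^d_\Phi(U,M(L))=0$ for every line bundle $L$ on $U$.
\item $H^{d-1}_\Phi(U,\KM_q/2)=0$ for all $q\ge d$.
\end{enumerate}
\end{proposition}

\begin{proof}
(1) By (M1), the group is generated by classes supported at single closed points $x\in U$ of codimension $d$. Take $d-1$ general functions of large degree that vanish at $x$ and equal $1$ on $\Sigma$. By Bertini's theorem they cut out a smooth scheme. Its component $C$ through $x$ is a curve, closed in $X$ and disjoint from $\Sigma$.

The group $\operatorname{Pic}(C)$ is divisible, being a quotient of the group of $k$-points of a Jacobian. So $L|_C$ is a square. Hence $L$ is a square on an \'etale neighbourhood $U'$ of $C$ in an affine open subset of $U$, and
\[
H^d_C(U,M(L))\cong H^d_C(U',M).
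\]
A class supported at $x$ is given by some $\alpha\in H^d_x(U',M)\cong M_{-d}(k)$. By (M2), it is the image of the class of $x$ under a morphism $\KMW_d\to M$, and this morphism is killed by a positive integer. On $U'$ we have $\KMW_d=\KM_d$, so the source of the induced map
\[
H^d_C(U',\KMW_d)\longrightarrow H^d_C(U',M)
\]
is the divisible group $\operatorname{Pic}(C)$. The map is therefore zero.

(2) Only $q=d$ and the $d$-dimensional components matter. Let $g|_\Sigma=1$. The open sets $X_{1-g}$ and $X_{g(1-g)}$ are smooth and affine, and the first contains $V(g)$. By excision and the long exact sequence, it suffices to prove that
\begin{equation}\label{two}
H^i(V,\KM_d/2)=0\qquad(i=d-2,\ d-1)
\end{equation}
for every smooth affine $V$ of pure dimension $d$.

For $\operatorname{char}k\ne2$ we argue as in \cite{FRS}. By the Milnor conjecture \cite{Voe}, the Bloch--Ogus spectral sequence \cite{BO} takes the form
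\[
E_2^{i,q}=H^i(V,\KM_q/2)\Longrightarrow H^{i+q}_{\text{\'et}}(V,\mZ/2).
\]
Its terms vanish if $i>q$ or $q>d$. So no differential enters or leaves $E^{i,d}$ when $i\ge d-2$. Since $V$ is affine and $i+d>d$, the abutment vanishes, and \eqref{two} follows.

If $\operatorname{char}k=2$, then $\KM_d/2$ is the kernel of $1-\mathcal C$ on $\Omega^d_V$, where $\mathcal C$ is the Cartier operator \cite{Kat,GS}. We claim that $1-\mathcal C$ is surjective on $\Omega^d(V)$. Choose generators of the algebra $\cO(V)$ and of the module $\Omega^d(V)$, and let $F_n$ be the span of the module generators multiplied by monomials of degree at most $n$. The rule $\mathcal C(a^2\omega)=a\,\mathcal C(\omega)$ gives $\mathcal C(F_n)\subset F_{\lfloor n/2\rfloor+c}$ for a constant $c$. So for large $n$ the finite-dimensional space $F_n$ is stable under the semilinear operator $\mathcal C$. It is the direct sum of a subspace on which $\mathcal C$ is nilpotent and a subspace with a basis of fixed vectors. On both, $1-\mathcal C$ is surjective, which proves the claim.

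The claim applies to all affine open subsets of $V$. Hence $1-\mathcal C:\Omega^d_V\to\Omega^d_V$ is an acyclic Zariski resolution of $\KM_d/2$, and $H^i(V,\KM_d/2)=0$ for all $i\ge1$.
\end{proof}

We can now prove Murthy's conjecture.

\begin{theorem}\label{smooth}
Let $A$ be a smooth affine algebra of dimension $d\ge2$. A projective $A$-module $P$ of rank $d-1$ splits if and only if $c_{d-1}(P)=0$.
\end{theorem}

\begin{proof}
Necessity and the case $d=2$ are clear. Let $r=d-1\ge2$ and $c_r(P)=0$. Apply Proposition~\ref{van} with $X=\Spec A$ and $\Sigma=\emptyset$. On $X$ we have $\bI^d(L)=\KM_d/2$, so the first obstruction vanishes by Propositions~\ref{obs}(3) and~\ref{van}(2). The second lies in $H^d(X,\pi_r(S_r)(L))$, which is zero by Propositions~\ref{tors} and~\ref{van}(1). The others lie in degrees greater than $d$.
\end{proof}

\section{Henselian algebras}

Let $X$ be a closed subscheme of a smooth affine $Y$. The \emph{henselization} $T$ of $Y$ along $X$ is the projective limit of the \'etale neighbourhoods of $X$. Its cohomology is the direct limit of theirs, so it is our substitute for \v Cech cohomology. The ideal $I$ of $X$ lies in the Jacobson radical of $\cO(T)$. For every ideal $J\subset I$, a morphism from $V(J)$ to a smooth affine $k$-scheme extends to $T$.

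\begin{theorem}\label{hens}
Suppose that $\dim X\le d$, where $d\ge3$. Let $M$ be a coefficient sheaf and $L$ a line bundle on $Y$. Then:
\begin{enumerate}
\item $H^i(T,M(L))=0$ for all $i>d$;
\item $H^d(T,M(L))=0$ if $M_{-d}(k)$ is torsion;
\item $H^{d-1}(T,\bI^d(L))=0$.
\end{enumerate}
\end{theorem}

The proof needs three lemmas. They are related to the tubular neighbourhood and rigidity theorems of \cite{Lev,Dru}, but they use neither transfers nor torsion coefficients. In the first one, $T$ may be any projective limit of smooth affine schemes with \'etale transition maps.

\begin{lemma}\label{supp}
Let $a,b:T\to Y$ be morphisms, let $g\in\cO(Y)$, and put $f=a^*g$. Let $J$ be an ideal such that $fJ$ lies in the Jacobson radical of $\cO(T)$, and suppose that $a\equiv b\pmod{f^2J}$. Then $b^*g$ is $f$ times a unit. Moreover, there is an isomorphism $a^*L\cong b^*L$ under which
\[
a^*\alpha=b^*\alpha\quad\text{in }H^i_{V(f)}(T,M(a^*L))
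\]
for every $\alpha\in H^i_{V(g)}(Y,M(L))$.
\end{lemma}

\begin{proof}
The first assertion holds because $b^*g\in f(1+fJ)$. The identification of $a^*L$ with $b^*L$ modulo $f^2J$ lifts to an isomorphism by Nakayama's lemma.

Let $\mathcal Y\to T\times Y$ be the scheme of isomorphisms between the pullbacks of $a^*L$ and $L$. It is smooth and affine over $T$, and $\alpha$ pulls back to a class on $\mathcal Y$ with coefficients in $M(a^*L)$. The morphisms $a,b$ lift to sections of $\mathcal Y$ that are congruent modulo $f^2$. We denote these by the same letters.

Embed $\mathcal Y$ in $\mA^n_T$. If a polynomial $G$ vanishes on $\mathcal Y$, then
\[
G(a+t(b-a))=\sum_{j\ge1}c_jt^j,\qquad c_j\in(f^2),\quad \sum_jc_j=0.
\]
This is divisible by $f^2t(t-1)$. So $a+t(b-a)$ maps the subscheme $V(f^2t(t-1))$ of $T\times\mA^1$ into $\mathcal Y$. Extend this map to a $T$-morphism $h:\Omega\to\mathcal Y$ on an \'etale neighbourhood $\Omega$ of that subscheme.

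We have $h^*g=f(1+fw)$ for some $w$. Hence $V(h^*g)$ is the disjoint union of $V(f)\times\mA^1$ and $V(1+fw)$. By excision, the component of $h^*\alpha$ along the first set is a class in $H^i_{V(f)\times\mA^1}(T\times\mA^1,M(a^*L))$. The second set misses $t=0$ and $t=1$, so this class restricts there to $a^*\alpha$ and $b^*\alpha$. They agree by homotopy invariance.
\end{proof}

\begin{lemma}\label{cong}
Let $T$ be a henselization as above, with ideal $I$. Let $a,b$ be morphisms from $T$ to a smooth affine $Y_0$ that agree modulo $I$. If $\alpha\in H^i(Y_0,M(L))$, where $L$ is a line bundle on $Y_0$ and $i\ge1$, then $a^*\alpha=0$ if and only if $b^*\alpha=0$.
\end{lemma}

\begin{proof}
By (M1), there are functions $g_1,\dots,g_n$ generating the unit ideal of $\cO(Y_0)$ such that $\alpha$ lifts to a class with support in $V(g_j)$ for each $j$. We prove the conclusion by induction on $m$, for all pairs $a,b$ such that
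\[
a\equiv b\pmod{\fa I},\qquad \fa=(a^*g_1^2,\dots,a^*g_m^2).
\]
The case $m=0$ is trivial, and the case $m=n$ is the lemma.

Put $\fa_1=(a^*g_1^2,\dots,a^*g_{m-1}^2)$ and $\fa_2=(b^*g_m^2)$. Since $b^*g_m^2-a^*g_m^2\in\fa I$, Nakayama's lemma gives $\fa=\fa_1+\fa_2$. Thus $a$ modulo $\fa_1I$ and $b$ modulo $\fa_2I$ glue to a morphism on $V(\fa_1I\cap\fa_2I)$. Extend it to $c:T\to Y_0$. The induction hypothesis applies to $a$ and $c$, and Lemma~\ref{supp} with $J=I$ applies to $b$ and $c$.
\end{proof}

A singular $X$ need not be a retract of its henselization. The next lemma shows that a retraction near the support of a class is enough.

\begin{lemma}\label{restr}
Let $g\in\cO(Y)$ be such that $X_{1-g}$ is smooth. Suppose that $\alpha\in H^i_{V(g)}(Y,M(L))$, $i\ge1$, restricts to zero in $H^i_{V(g)}(X_{1-g},M(L))$. Then the image of $\alpha$ in $H^i(T,M(L))$ is zero.
\end{lemma}

\begin{proof}
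Since $X_{1-g}$ is smooth and affine, there is a retraction $\rho:Y'\to X_{1-g}$ on an \'etale neighbourhood $Y'$ of $X_{1-g}$ in $Y_{1-g}$. Put $f=\rho^*g$ and $T'=Y'\times_YT$, and let $D'=V(f^2)\subset T'$.

The scheme $D'$ is affine and quasi-finite over $T$. Its fibre over $X$ is the closed subscheme $X\cap V(g^2)$ of $X$. By Zariski's main theorem, $D'$ is open in a finite $T$-scheme, and idempotents of the latter lift from its fibre over $X$ \cite[Tag 09XI]{Sta}. Hence $D'$ has an open and closed subscheme $D$ that is finite over $T$ and has the same fibre over $X$. By Nakayama's lemma, $D\to T$ is a closed immersion. Since $T'\to T$ is \'etale, $T$ and $T'$ have the same henselization $T_D$ along $D$. The ideal of $D$ in $T_D$ is $(f^2)$.

The inclusion $X\to Y$ and the map $\rho|_D$ agree on $X\cap D$. So they glue to a morphism on $X\cup D$, which extends to $b:T\to Y$. On $T_D$ we have $b\equiv\rho\pmod{f^2}$. By Lemma~\ref{supp} with $J=(1)$, the functions $b^*g$ and $f$ generate the same ideal on $T_D$. The same lemma shows that $b^*\alpha$ vanishes in the cohomology of $T_D$ with supports in $D$, because $\rho^*\alpha=0$.

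In particular, the underlying set of $D$ is open and closed in $V(b^*g)\subset T$. Its complement there is closed in $T$ and misses $X$, so it is empty. By excision, $b^*\alpha=0$ on $T$. Finally, $b$ agrees on $X$ with the canonical map $T\to Y$, and Lemma~\ref{cong} completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{hens}]
We may assume that $X$ is reduced, since this does not change $T$. Each class $\alpha$ under consideration comes from an \'etale neighbourhood, which we rename $Y$. Part (1) follows from Lemma~\ref{move1} with $\Sigma=X$. By \eqref{filt}, part (3) reduces to the vanishing of $H^{d-1}(T,\KM_q/2)$ for $d\le q\le\dim Y$.

Let $\Sigma$ be the singular locus of $X$, so that $\dim\Sigma\le d-1$. By Lemma~\ref{move1} in case (2), and by Lemma~\ref{move2} in case (3), $\alpha$ vanishes on a Zariski neighbourhood of $\Sigma$. So it lifts to a class supported on a closed set $W\subset Y$ disjoint from $\Sigma$. By Proposition~\ref{van}, after enlarging $W$ this class restricts to zero in the cohomology of $X\setminus\Sigma$ with supports in $W\cap X$. Choose $g$ with $g|_W=0$ and $g|_\Sigma=1$. Then $X_{1-g}$ is smooth, and Lemma~\ref{restr} applies.
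\end{proof}

\section{Arbitrary affine algebras}

Let $A$ be an affine algebra and $X=\Spec A$. Fulton's \emph{Chow cohomology} \cite[\S3]{Ful} is the ring
\[
CH^*(X)=\varinjlim_{X\to Y}CH^*(Y),
\]
where $Y$ runs over smooth affine $k$-schemes.\footnote{Fulton allows quasi-projective $Y$. For affine $X$ this makes no difference, by Jouanolou's device.} An element is represented by a map $X\to Y$ and a class $y\in CH^*(Y)$. Two representatives are equivalent if they are joined by a chain of pullbacks along morphisms compatible with the maps from $X$. For smooth $X$ this is the usual Chow ring.

Every projective $A$-module $P$ is pulled back from a bundle $E$ on some $Y$, for instance on a scheme of idempotent matrices. One sets $c_i(P)=[c_i(E)]$. Two choices are compared on the scheme of isomorphisms between the two bundles, so this is well defined. The usual formulas for Chern classes hold.

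\begin{theorem}\label{main}
Let $A$ be an affine algebra, and let $P$ be a projective $A$-module of rank $r\ge\max(1,\dim A-1)$. Then $P$ splits if and only if $c_r(P)=0$ in $CH^r(\Spec A)$.
\end{theorem}

The index category of the limit is not filtered, so we first record what vanishing in it means.

\begin{lemma}\label{null}
If $y\in CH^r(Y)$, $r\ge1$, represents zero in $CH^r(X)$, then there is a factorization $X\to Y'\to Y$ with $Y'$ smooth and affine and $y|_{Y'}=0$.
\end{lemma}

\begin{proof}
Call $y$ \emph{null} if such a factorization exists. It suffices to show that for a morphism $u:Y_1\to Y$ under $X$, the class $y$ is null if and only if $u^*y$ is. One direction is clear. For the other, let $y$ vanish on $Y_2\to Y$, and embed $X$ as a closed subscheme of $Y_1\times Y_2\times\mA^n$ compatibly with the given maps. The two maps from the henselization to $Y$ agree on $X$, and the one through $Y_2$ kills $y$. By Lemma~\ref{cong} with $M=\KM_r$, so does the one through $Y_1$. Hence $u^*y$ vanishes on an \'etale neighbourhood of $X$.
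\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
Necessity follows from the Whitney formula. Suppose that $c_r(P)=0$. By Lemma~\ref{null}, $P$ is pulled back from a bundle $E$ with $c_r(E)=0$ on a smooth affine $Y$. If $r=1$, then $E$ is trivial. Let $r\ge2$, and put $d=r+1$ and $L=\det E$. Replacing $Y$ by $Y\times\mA^n$, we may assume that $X$ is closed in $Y$.

By Proposition~\ref{obs}(3) and Theorem~\ref{hens}(3), the class $e(E)$ vanishes on an \'etale neighbourhood of $X$. There $E$ has an $(r-1)$-section. Its obstruction has degree $d$ and coefficients in $\pi_r(S_r)(L)$. By Proposition~\ref{tors} and Theorem~\ref{hens}(2), it vanishes on a further neighbourhood. Each later obstruction has degree greater than $d$, so it vanishes on a further neighbourhood by Theorem~\ref{hens}(1).

All these neighbourhoods have dimension at most $\dim Y$. After finitely many steps, Proposition~\ref{obs}(2) shows that $E$ splits on one of them. Restricting to $X$, we conclude that $P$ splits.
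\end{proof}

Fulton's ring maps to every contravariant theory that extends the Chow ring of smooth varieties. We do not know how far it can be coarsened in Theorem~\ref{main}.

\begin{question}
For singular $A$, is it enough that $c_r(P)$ vanish in the motivic cohomology group $H^{2r}(\Spec A,\mZ(r))$ of Elmanto and Morrow \cite{EM}?
\end{question}

\section{Examples}

\subsection{Numbers of generators}
Define the Segre classes of $P$ by $\sum s_i(P)=c(P)^{-1}$. For smooth algebras in characteristic zero, results of the following kind appear in \cite{AOSS}.

\begin{corollary}
Let $A$ be an affine algebra of dimension $d\ge2$. A projective $A$-module $P$ of rank $n\ge2$ is generated by $n+d-2$ elements if and only if $s_{d-1}(P)=s_d(P)=0$.
\end{corollary}

\begin{proof}
If $P\oplus Q$ is free of rank $n+d-2$, then $Q$ has rank $d-2$, and $s_i(P)=c_i(Q)=0$ for $i>d-2$. Conversely, by the Forster--Swan theorem, $P\oplus Q\cong A^{n+d}$ for some $Q$ of rank $d$. We have $c_d(Q)=c_{d-1}(Q)=0$, so two applications of Theorem~\ref{main} give $Q\cong Q'\oplus A^2$. The module $P\oplus Q'$ is stably free of rank $n+d-2\ge d$. It is free by Suslin's cancellation theorem \cite{Sus2}.
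\end{proof}

\subsection{Explicit modules}

\begin{example}
Let $L_1,L_2$ be invertible modules over an affine algebra $A$ of dimension $d\ge3$, and suppose that $L_1^{\otimes m}\cong A$. Then $c_1(L_1)c_1(L_2^{\otimes m})=0$. So $L_1\oplus L_2^{\otimes m}\oplus Q$ splits for every projective $Q$ of rank $d-3$. The algebra may have arbitrary singularities, and $m$ may be divisible by the characteristic.
\end{example}

\begin{example}
Mohan Kumar \cite{MK} constructed non-free stably free modules of rank $2$ on a smooth affine fourfold over $k$, and on a smooth affine threefold over $k(t)$. Their Chern classes vanish. They do not split, since a stably free module of rank one is free. Thus in Theorem~\ref{main} one can neither replace $\dim A-1$ by $\dim A-2$ nor allow an arbitrary base field.
\end{example}

\section{Appendix}

Let $Y$ be a smooth affine $k$-scheme and $\Sigma\subset Y$ a nonempty reduced closed subscheme. In the proofs we may assume that $Y$ is connected, of dimension $N$. Fix a closed embedding of $Y$ in an affine space. A \emph{general map} $Y\to\mA^m$ is one whose components are general polynomials of degree at most $3$. It is finite on any given closed subset of dimension at most $m$. Such polynomials take arbitrary values at three given points and have arbitrary $1$-jets at two given points. This justifies the dimension counts below.

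The first lemma combines Chow's count of excess intersections \cite{Rob} with the effacement argument of Quillen and Gabber \cite{CHK}.

\begin{lemma}\label{move1}
Let $M$ be a coefficient sheaf and $i>\dim\Sigma$. Every class $\alpha\in H^i(Y,M(L))$ vanishes on a Zariski neighbourhood of $\Sigma$.
\end{lemma}

\begin{proof}
Lift $\alpha$ to a class with support in a closed set $Z$ of codimension at least $i$. If $Z\cap\Sigma\ne\emptyset$, we shall lower its dimension, counting the empty set as having dimension $-1$. This suffices.

Fix a finite set $F_0$ of closed points of $Z\cap\Sigma$ meeting each of its irreducible components. Let $p:Y\to\mA^{N-1}$ be general. Then $p|_Z$ is finite and $p$ is smooth at $F_0$. As $\dim(\Sigma\times Z)\le N-1$, there are only finitely many pairs $(x,z)\in\Sigma\times Z$ with $x\ne z$ and $p(x)=p(z)$, and $p$ is smooth at both members of each. Let $F$ consist of $F_0$ and the first members of these pairs. The closed set $Z'=p^{-1}(p(Z))$ satisfies
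\begin{equation}\label{meet}
Z'\cap\Sigma=(Z\cap\Sigma)\cup F .
\end{equation}

Let $T$ be the semilocalization of $Y$ at $F$. We claim that $\alpha$ vanishes in $H^i_{Z'}(T,M(L))$. Put $C=T\times_{\mA^{N-1}}Y$. Let $\Delta:T\to C$ be the diagonal, let $Z_C$ be the preimage of $Z$ under $C\to Y$, and put $B=Z_C\cup\Delta(T)$. Then $B$ is finite over $T$. By the choice of $F$, the map $C\to T$ is smooth of relative dimension one at the finitely many closed points of $B$.

Choose a function on $C$ that takes distinct values at these points and has nonzero differential along the fibres there. It defines a $T$-morphism $\tau:C\to\mA^1_T$ that is \'etale along $B$. By Nakayama's lemma, $\tau|_B$ is a closed immersion. Shrink $C$ around $B$ so that $\tau$ is \'etale, $\tau^{-1}(\tau(B))=B$, and the pullback of $L$ from $Y$ is trivial. By excision, the pullback of $\alpha$ to $C$ equals $\tau^*\gamma$ for some $\gamma\in H^i_{\tau(Z_C)}(\mP^1_T,M)$. Thus $\alpha|_T=(\tau\Delta)^*\gamma$.

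The sections $\tau\Delta$ and $\infty$ of $\mP^1_T$ are disjoint, so they are joined by a $T$-morphism $T\times\mA^1\to\mP^1_T$. The support of $\gamma$ lies over $Z'$ and misses $\infty$. Homotopy invariance with supports in $Z'$ now proves the claim.

Consequently $\alpha$ lifts to a class with support in $Z'\setminus V$, for some open $V\supset F$. By (M1), this support can be shrunk to a closed subset $Z_1$ of codimension at least $i$. By \eqref{meet}, we have $Z_1\cap\Sigma\subset(Z\cap\Sigma)\setminus V$, which has smaller dimension than $Z\cap\Sigma$.
\end{proof}

In the second lemma we use Chow's projection method in Rost's complex \cite{Ros} for $\KM_*/2$. This complex admits finite pushforward, flat pullback and multiplication by units. The last step is modelled on Quillen's patching argument \cite{Qui}.

\begin{lemma}\label{move2}
Let $q>i\ge\max(1,\dim\Sigma)$. Every class $\alpha\in H^i(Y,\KM_q/2)$ vanishes on a Zariski neighbourhood of $\Sigma$.
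\end{lemma}

\begin{proof}
Represent $\alpha$ by a cocycle $\zeta$ with support $Z$ of pure codimension $i$, and write its coefficients as sums of symbols. Choose a nowhere dense closed $B\subset Z$ outside which $Z$ is smooth and all entries of the symbols are units. Let $\pi:Y\to\mA^N$ be general. It is finite and flat. Since $H^i(\mA^N,\KM_q/2)=0$, the cocycle $\zeta'=\zeta-\pi^*\pi_*\zeta$ also represents $\alpha$.

Call $(x,z)\in\Sigma\times Z$ a \emph{pair} if $x\ne z$ and $\pi(x)=\pi(z)$. Since $\dim(\Sigma\times Z)\le N$, dimension counts give the following.
\begin{itemize}
\item[(a)] There are finitely many pairs, and at most one for each $x$.
\item[(b)] For each pair, $z\notin B$, the scheme $\Sigma$ is smooth of dimension $i$ at $x$, the map $\pi$ is \'etale at $x$ and $z$, and the images of $T_x\Sigma$ and $T_zZ$ are complementary. If $Z\cap\Sigma$ is finite, then $x\notin Z$.
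\item[(c)] The map $\pi$ is \'etale at some point of each irreducible component of $Z\cap\Sigma$.
\end{itemize}

Let $x\in\Sigma$. If no point of $Z$ lies over $\pi(x)$, then $\zeta'=0$ near $x$. Suppose that exactly one point $z\in Z$ lies over $\pi(x)$, and that $\pi$ is \'etale at $x$ and $z$. Then $Z\to\mA^N$ is a closed immersion over a neighbourhood of $\pi(x)$. So near $x$ the cocycle $\pi^*\pi_*\zeta$ is an \'etale pullback of the part of $\zeta$ near $z$. If $z=x$, it coincides with $\zeta$ near $x$.

Hence the support of $\zeta'$ meets $\Sigma$ only at first members of pairs and at points of $Z\cap\Sigma$ where $\pi$ is not \'etale. Repeating the construction, we may assume that $Z\cap\Sigma$ is finite. After one more step only pairs remain. By (b), on some affine neighbourhood $V$ of $\Sigma$ the class $\alpha$ is then a sum of cocycles
\[
\{u_1,\dots,u_{q-i}\}\,[W].
\]
Here $W\subset V$ is closed and integral of codimension $i$, the scheme $W\cap\Sigma$ is finite and reduced, and the $u_j$ are units on $W$.

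Consider one such term, shrinking $V$ around $\Sigma$ as needed. Multiplying $u_1$ by a square, we arrange that $u_1=1$ on $W\cap\Sigma$. Then $u_1$ extends to a unit $1+\varepsilon$ on $V$ with $\varepsilon|_\Sigma=0$. The term is $\{1+\varepsilon\}\beta$, where $\beta\in H^i(V,\KM_{q-1}/2)$.

By (M1), there are $s_1,\dots,s_n\in\cO(V)$ with sum $1$ such that $\beta$ vanishes on each $V_{s_j}$. Put $v_j=1+(s_1+\dots+s_j)\varepsilon$ and $v_0=1$. These are units near $\Sigma$, and
\[
1+\varepsilon=\prod_{j=1}^n v_j/v_{j-1}.
\]
The $j$-th factor equals $1$ on $V(s_j)$, and $\beta$ is represented by a cocycle supported in $V(s_j)$. So $\{v_j/v_{j-1}\}\beta=0$ for every $j$, and the term vanishes near $\Sigma$.
\end{proof}

\end{document}
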